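\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{MThm}{Main Theorem}
\newtheorem{Corint}{Corollary}
\renewcommand{\theCorint}{\Alph{Corint}}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Cs}{\mbox{C$^\ast$}}
\newcommand{\Cr}{{\rm C}^\ast_{\mathrm r}}
\newcommand{\Cc}{C_{\mathrm c}}
\newcommand{\GL}{\overline{GL}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dom}{dom}

\title[Simple crossed products have stable rank one]{Narrow {\'e}tale groupoids and stable rank one for all simple crossed products by amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
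\subjclass[2020]{Primary~46L05, Secondary~37B05, 46L55}
\keywords{Stable rank one, amenable groups, crossed products, almost finiteness.}
\begin{document}
\begin{abstract}
We introduce a property of {\'e}tale groupoids, called narrowness, and prove that it gives stable rank one for the reduced C$^\ast$-algebra of a minimal essentially principal groupoid with an invariant probability measure. On infinite unit spaces, minimal almost finite groupoids are narrow, and so are all minimal actions of amenable groups.

As a consequence, every simple crossed product of a compact Hausdorff space by a discrete amenable group has stable rank one. No Rokhlin property, comparison property, or dimension bound is assumed, and the action need only be topologically free.
\end{abstract}
\maketitle

\section{Introduction}
Stable rank is a dimension theory for \Cs-algebras due to Rieffel \cite{Rie}. Its lowest value has a concrete meaning: a unital \Cs-algebra has stable rank one when its invertible elements are dense. Villadsen \cite{Vil} showed that this can fail for simple nuclear stably finite \Cs-algebras. No such failure has been found among the simple crossed products $C(X)\rtimes\Gamma$ by amenable groups, although these include algebras that are not $\mathcal Z$-stable \cite{GK}. The purpose of this paper is to prove that there is none.

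We first recall what was known. Suzuki \cite{Suz} proved that the reduced \Cs-algebra of a minimal almost finite groupoid has stable rank one. Alboiu and Lutley \cite{AL} treated all minimal homeomorphisms of infinite compact metric spaces, confirming a conjecture of Archey, Niu, and Phillips (see \cite{AP}). Li and Niu \cite{LN} proved stable rank one for free minimal actions of amenable groups with the uniform Rokhlin property and Cuntz comparison of open sets. This covers $\mathbb Z^d$, and by work of Naryshkin \cite{Nar22,Nar24} it covers all countable FC groups. Bell, Geffen, and Kerr \cite{BGK} gave a shorter proof under the uniform Rokhlin property and dynamical comparison. Recently Glasner and Liu \cite{GL} established comparison for all actions of countably infinite amenable groups on totally disconnected compact spaces. Their work settles the question for free actions on finite-dimensional compact metrizable spaces and, together with \cite{Suz}, for actions with a totally disconnected free factor. Elek and Tim\'ar \cite{ET} extended it to minimal principal amenable groupoids on the Cantor set. For a general amenable group acting on an infinite-dimensional space, to our knowledge neither the uniform Rokhlin property nor comparison is available, and the stable rank was unknown.

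The arguments above cut the orbits into finite pieces. We use a weaker structure. Call a groupoid \emph{narrow} if its unit space can be exhausted by a finite chain of open sets in such a way that, at each stage, the interface between the part already covered and the rest can be moved into a prescribed open set (Definition \ref{Def:narrow}). Only one interface has to be small at a time, and no towers are involved.

\begin{MThm}
Let $G$ be a minimal {\'e}tale groupoid with infinite compact unit space.
\begin{enumerate}[\upshape (1)]
\item If $G$ is narrow and essentially principal, and admits an invariant probability measure, then $\Cr(G)$ has stable rank one.
\item If $G$ is almost finite, or is the transformation groupoid of an action of an amenable group, then $G$ is narrow.
\end{enumerate}
\end{MThm}

Minimal almost finite groupoids are essentially principal and have invariant measures, so the Main Theorem contains that of \cite{Suz}. Its principal consequence is the following.

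\begin{Corint}\label{Cor:A}
Let a discrete amenable group $\Gamma$ act minimally and topologically freely on a compact Hausdorff space $X$. Then $C(X)\rtimes\Gamma$ has stable rank one. Equivalently, every simple crossed product of a unital commutative \Cs-algebra by a discrete amenable group has stable rank one.
\end{Corint}

The group may be uncountable and the space need not be metrizable. None of the three hypotheses can be deleted (Remark \ref{Rem:sharp}). Narrowness also passes to products, which yields non-nuclear examples. The next statement should be compared with the theorem on product actions in \cite{BGK}, where the first factor is assumed to have the uniform Rokhlin property and comparison.

\begin{Corint}\label{Cor:B}
Let $\Gamma$ and $X$ be as in Corollary \ref{Cor:A}, with $X$ infinite. Let any discrete group $\Lambda$ act minimally and topologically freely on a compact Hausdorff space $Y$, preserving a probability measure. Then $C(X\times Y)\rtimes_{\mathrm r}(\Gamma\times\Lambda)$ has stable rank one.
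\end{Corint}

Known consequences of stable rank one now apply without dynamical restrictions.

\begin{Corint}\label{Cor:C}
Let $\mathcal A=C(X)\rtimes\Gamma$ be as in Corollary \ref{Cor:A}. Then $\mathcal A$ has cancellation of projections, and $K_1(\mathcal A)$ is the group of connected components of the unitary group of $\mathcal A$. If $\Gamma$ is countable and $X$ is infinite and metrizable, then every lower semicontinuous affine function $T(\mathcal A)\to(0,\infty]$ on the tracial state space is the rank function of a positive element of $\mathcal A\otimes\mathbb K$.
\end{Corint}

Let us describe the proof and its sources. Following R{\o}rdam \cite{Ror}, it is enough to approximate two-sided zero divisors by invertibles. As in \cite{Suz,LN,BGK}, we arrange that the zero divisor vanishes on an open set. We then use this open set as a storage area: the element is built up along the chain, and only the current interface is stored. This writes it as a product of self-adjoint and unipotent elements.

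To find the chain for an amenable group we need two things. First, a lemma of Petridis \cite{Pet} from additive combinatorics provides a F{\o}lner set $T$ such that \emph{every} union of translates of $T$ has small boundary. This replaces tilings and needs no freeness. Second, the interfaces must be moved into a given open set. Here we build on the implication $3a\le 2b\Rightarrow a\le b$ of Glasner and Liu \cite[Theorem B]{GL} for totally disconnected spaces, and on their idea of iterating it. We prove a version for subshifts of $[0,1]^\Gamma$ with an additive error, and the error stays bounded under iteration. Our proof is self-contained and does not assume the results of \cite{GL}.

\subsection*{Organization of the paper}
Section \ref{Sec:pre} contains notation and standard facts. Narrow groupoids are defined in Section \ref{Sec:narrow}, where almost finite groupoids and products are treated. Part (1) of the Main Theorem is proved in Section \ref{Sec:sr}. Section \ref{Sec:amen} completes part (2) and is independent of Section \ref{Sec:sr}. The corollaries are derived in Section \ref{Sec:app}.

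\section{Preliminaries}\label{Sec:pre}
\subsection*{Notations}
\begin{itemize}
\item We write $\sharp S$ for the cardinality of a set $S$, and $\chi_S$ for its characteristic function.
\item The closure, interior, and boundary of $S$ are $\cl(S)$, $\inte(S)$, and $\partial S$. Supports of functions are closed.
\item For a partially defined map $\varphi$, we write $\varphi(S)$ for $\varphi(S\cap\dom\varphi)$.
\item Groups are discrete, with unit $e$. Compact spaces are Hausdorff, and measures on them are regular Borel measures.
\end{itemize}

\subsection{Groupoids}
As in \cite{Suz}, a groupoid $G$ is locally compact, Hausdorff, and {\'e}tale, and its unit space $X=G^{(0)}$ is compact. A \emph{$G$-set} is a subset on which the range map $r$ and the source map $s$ are injective. For $C\subset G$ and $D\subset X$ put
\[C\cdot D:=\{r(\gamma):\gamma\in C,\ s(\gamma)\in D\}.\]
This set is compact if $C$ and $D$ are. The groupoid is \emph{minimal} if every orbit $G\cdot\{x\}$ is dense. It is \emph{essentially principal} if $\{\gamma\in G\setminus X:r(\gamma)=s(\gamma)\}$ has empty interior. A transformation groupoid is essentially principal exactly when the action is \emph{topologically free}, that is, when each $g\ne e$ has a nowhere dense set of fixed points.

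We denote by $M(G)$ the set of invariant probability measures on $X$, and by $E\colon\Cr(G)\to C(X)$ the canonical faithful conditional expectation. If $G$ is minimal and $\mu\in M(G)$, then $\mu$ has full support, so $\mu\circ E$ is a faithful trace.

\begin{Lem}\label{Lem:basic}
Let $G$ be minimal with infinite unit space $X$, and let $U\subset X$ be nonempty and open.
\begin{enumerate}[\upshape (1)]
\item Every orbit meets $U$ in an infinite set. For each $n$ there are a nonempty open set $O\subset U$ and $n$ open $G$-sets with source $O$ whose ranges have pairwise disjoint closures contained in $U$.
\item If $G$ is essentially principal and $C\subset G$ is compact, there is a nonempty open set $P\subset U$ such that every $\gamma\in C$ with $r(\gamma),s(\gamma)\in P$ is a unit.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The space $X$ has no isolated point, since otherwise it would be a single discrete orbit. This gives the first claim. For the second, take $n$ arrows from a point of $U$ to distinct points of $U$, and small neighborhoods of them.

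(2) Cover $C\setminus X$ by finitely many compact sets $V$, each inside an open $G$-set $V'\subset G\setminus X$, and shrink $U$ once for each $V$. If $U\not\subset s(V)$, remove $s(V)$ from $U$. Otherwise some $\gamma\in V'$ has $s(\gamma)\in U$ and $r(\gamma)\ne s(\gamma)$, and a small neighborhood $P$ of $s(\gamma)$ satisfies $(V'\cdot P)\cap P=\emptyset$.
\end{proof}

\subsection{Subequivalence}\label{ss:sub}
For $A\subset X$ and an open set $U\subset X$, write $A\precsim U$ if there are finitely many open $G$-sets $V_l$ whose sources cover $A$ and whose ranges are pairwise disjoint subsets of $U$. This relation is transitive.

Suppose that $A$ is compact. Choose real functions $\psi_l\in\Cc(s(V_l))$ with $\sum_l\psi_l^2=1$ near $A$, and put $v:=\sum_l(\psi_l\circ s)\chi_{V_l}\in\Cc(G)$. Then
\begin{equation}\label{eq:v}
r(\supp v)\subset U,\qquad v^\ast v\in C(X),\qquad v^\ast v=1\text{ on a neighborhood of }A.
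\end{equation}

\subsection{Stable rank}
For a unital \Cs-algebra $\mathcal A$, let $\GL(\mathcal A)$ be the closure of the set of invertible elements. Thus $\mathcal A$ has stable rank one if and only if $\GL(\mathcal A)=\mathcal A$ \cite[Proposition 3.1]{Rie}. The set $\GL(\mathcal A)$ is closed under products and adjoints. It contains every self-adjoint element, and every element $1+y$ with $y^2=0$.

If $\mathcal A$ has a faithful trace, every non-invertible $a\in\mathcal A$ is a limit of two-sided zero divisors \cite[Proposition 3.2]{Ror}. Indeed, neither $a^\ast a$ nor $aa^\ast$ is invertible. Let $k\colon[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,\infty)$. Then $ak(a^\ast a)=k(aa^\ast)a$ is close to $a$ for small $\delta$. It is annihilated on the left by $(\delta-aa^\ast)_+\ne0$ and on the right by $(\delta-a^\ast a)_+\neq0$.

\section{Narrow groupoids}\label{Sec:narrow}
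The following definition is modeled on the vertex separation number, or pathwidth, of a finite graph.

\begin{Def}\label{Def:narrow}
Let $C\subset G$ be compact and let $U\subset X$ be nonempty and open. A \emph{$(C,U)$-filtration} is a chain of open sets
\[\emptyset=Z_0\subset Z_1\subset\cdots\subset Z_N=X\]
whose \emph{interfaces}
\[I_i:=\cl(Z_i)\cap\bigl(C\cdot(X\setminus Z_{i-1})\bigr)\qquad(1\le i\le N)\]
all satisfy $I_i\precsim U$. We say that $G$ is \emph{narrow} if it has a $(C,U)$-filtration for every such pair.
\end{Def}

For the next proposition we use the terminology of \cite[Section 3]{Suz}. An elementary subgroupoid is a compact open principal subgroupoid containing $X$ and having a clopen fundamental domain. Almost finiteness means that $G$ is covered by compact open $G$-sets and that it has a $(C,\epsilon)$-invariant elementary subgroupoid for every compact $C$ and $\epsilon>0$. For a minimal almost finite $G$ with infinite unit space, the following are proved in \cite[Lemmas 3.8--3.11, 3.14, 3.15]{Suz}.
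\begin{enumerate}[(a)]
\item $G$ is essentially principal and $M(G)\neq\emptyset$.
\item If $V$ is a compact $G$-set and $K$ is a $(V\cup V^{-1},\epsilon)$-invariant elementary subgroupoid, then $\mu(r(V\setminus K))<\epsilon$ for all $\mu\in M(G)$.
\item Every nonempty open set meets all orbits of some elementary subgroupoid.
\item For each $\epsilon>0$, every clopen set has a finite clopen partition whose members have measure less than $\epsilon$ for all $\mu\in M(G)$.
\item If $A,B$ are clopen and $\mu(A)<\mu(B)$ for all $\mu\in M(G)$, then $A\precsim B$.
\end{enumerate}

\begin{Prop}\label{Prop:af}
A minimal almost finite groupoid with infinite unit space is narrow.
\end{Prop}
\begin{proof}
Let $C$ and $U$ be given. Let $D$ be a fundamental domain of an elementary subgroupoid all of whose orbits meet $U$. Then $D\precsim U$, and $\delta:=\min_{\mu\in M(G)}\mu(D)$ is positive.

Cover $C$ by compact open $G$-sets $V_1,\ldots,V_m$. By (b) there is an elementary subgroupoid $K$ such that the clopen set $B:=\bigcup_l r(V_l\setminus K)$ has measure less than $\delta/2$ for all $\mu\in M(G)$. Apply (d) to a fundamental domain of $K$ and saturate the pieces. We obtain a partition of $X$ into $K$-invariant clopen sets $P_1,\ldots,P_N$, each of measure less than $\delta/2$ for all $\mu\in M(G)$.

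Put $Z_i:=P_1\cup\cdots\cup P_i$. A point of $I_i$ lies in $Z_i$ and is the range of an arrow $\gamma\in C$ with $s(\gamma)\notin Z_{i-1}$. It lies in $P_i$ if $\gamma\in K$, and in $B$ otherwise. By (e), $I_i\subset B\cup P_i\precsim D\precsim U$.
\end{proof}

\begin{Prop}\label{Prop:prod}
Let $G_1,G_2$ be minimal groupoids with unit spaces $X_1,X_2$. If $X_1$ is infinite and $G_1$ is narrow, then $G_1\times G_2$ is narrow.
\end{Prop}
\begin{proof}
It suffices to consider $C=C_1\times C_2$ and $U=U_1\times U_2$. Choose open $G_2$-sets $V_1,\ldots,V_m$ with ranges in $U_2$ whose sources cover $X_2$. By Lemma \ref{Lem:basic}, choose open $G_1$-sets $V'_1,\ldots,V'_m$ with a common nonempty source $O$ and pairwise disjoint ranges in $U_1$. The sets $V_l'\times V_l$ show that $O\times X_2\precsim U$. Hence, if $(Z_i)$ is a $(C_1,O)$-filtration, then $(Z_i\times X_2)$ is a $(C,U)$-filtration.
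\end{proof}

\section{Stable rank of \Cs-algebras of narrow groupoids}\label{Sec:sr}
In this section $G$ is minimal with infinite unit space $X$, and $\mathcal A:=\Cr(G)$. The first lemma plays the role of \cite[Lemma 4.1]{Suz}; see also \cite{LN,BGK}. We do not need the multipliers to be unitary, which shortens the proof.

\begin{Lem}\label{Lem:zero}
Assume that $G$ is essentially principal. Let $a\in\mathcal A$ satisfy $xa=0$ for some nonzero $x\in\mathcal A$. Let $O\subset X$ be nonempty and open, and let $\epsilon>0$. Then there are $t\in\mathcal A$, $u\in\GL(\mathcal A)$, and a nonempty open set $U\subset O$ such that
\[C_0(U)t=0,\qquad \|uta-a\|<\epsilon.\]
\end{Lem}
\begin{proof}
We may assume $x\ge0$. Choose $\rho>0$ with $\|E(x^2)\|>\rho^2$. Choose $x_0\in\Cc(G)$ so close to $x$ that $k:=E(x_0^\ast x_0)$ has norm greater than $\rho^2$ and $\|x_0^\ast a\|<\rho\epsilon/2$. Take $P\subset\{k>\rho^2\}$ as in Lemma \ref{Lem:basic} (2) for the compact set $\supp(x_0^\ast x_0)$, and fix $z\in P$.

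The set $\supp(x_0)\cdot\{z\}$ is finite. So there is $\gamma\in G$ with $r(\gamma)=z$ whose source lies in $O$ but outside this set. By compactness of $\supp(x_0)$, a sufficiently small open $G$-set $V\ni\gamma$ satisfies
\[r(V)\subset P,\qquad s(V)\subset O,\qquad s(V)\cap\bigl(\supp(x_0)\cdot r(V)\bigr)=\emptyset.\]
Choose $w\in\Cc(V)$ with $0\le w\le(k\circ r)^{-1/2}$ and with equality on the right near $\gamma$. Put $v:=x_0w$. By the choice of $P$, the element $v^\ast v=w^\ast kw$ is a function in $C_0(s(V))$ with values in $[0,1]$, equal to $1$ near $s(\gamma)$. Moreover
\[v^2=0,\qquad C_0(s(V))v=0,\qquad \|v^\ast a\|\le\rho^{-1}\|x_0^\ast a\|<\epsilon/2.\]

Choose $f\in C(X,[0,1])$ supported in $\{v^\ast v=1\}$ and equal to $1$ on a nonempty open set $U$. Put
\[t:=1-f+vf,\qquad u:=(1-vv^\ast)(1+v^\ast)=1+(1-v)v^\ast.\]
Then $u\in\GL(\mathcal A)$ and $C_0(U)t=0$. Since $v^\ast f=0$ and $v^\ast vf=f$, we have $v^\ast t=v^\ast+f$. Therefore
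\[ut=t+(1-v)(v^\ast+f)=1+(1-v)v^\ast,\]
and $\|uta-a\|\le2\|v^\ast a\|<\epsilon$.
\end{proof}

The next proposition is the only place where narrowness is used.

\begin{Prop}\label{Prop:factor}
Assume that $G$ is narrow. Let $b\in\Cc(G)$, and suppose that some nonempty open set $U\subset X$ is disjoint from $r(\supp b)\cup s(\supp b)$. Then $b\in\GL(\mathcal A)$.
\end{Prop}
\begin{proof}
By Lemma \ref{Lem:basic}, choose nonempty open sets $U_0,U_1$ with disjoint closures contained in $U$ and with $U_0\precsim U_1$. Subscripts of these two sets are read modulo $2$. Choose $p_1,p_2,q\in C(X,[0,1])$ such that
\[p_1=1\text{ on }X\setminus U,\qquad p_2=1\text{ on }\supp p_1,\qquad q=1\text{ on }\supp p_2,\]
and such that $\supp q$ is disjoint from $\cl(U_0)\cup\cl(U_1)$. Put $a:=b-p_2$. Then $b=p_1(q+a)$, so it suffices to prove that $q+a\in\GL(\mathcal A)$. Note that $q=1$ on $r(\supp a)\cup s(\supp a)$.

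Put $C:=(\supp a)^{-1}$ and take a $(C,U_0)$-filtration $(Z_i)_{i=0}^N$. The compact sets $D_i:=C\cdot(X\setminus Z_{i-1})$, $1\le i\le N+1$, decrease with $i$, and $q=1$ on each of them. By \eqref{eq:v}, for $1\le i\le N$ there are $v_i\in\Cc(G)$ and open sets $O_i\supset\cl(Z_i)\cap D_i$ with
\[r(\supp v_i)\subset U_i,\qquad v_i^\ast v_i\in C(X),\qquad v_i^\ast v_i=1\text{ on }O_i.\]
Put $v_{N+1}:=0$ and $O_{N+1}:=\emptyset$.

The set $\cl(Z_i)$ is disjoint from the closed set $(D_i\setminus O_i)\cup(D_{i+1}\setminus O_{i+1})$. Choose $h_i\in C(X,[0,1])$ equal to $1$ on $\cl(Z_i)$ whose support is disjoint from that closed set, and put $h_0:=0$. Thus $h_N=1$. Since $h_i-h_{i-1}$ vanishes on $Z_{i-1}$,
\begin{equation}\label{eq:read}
(h_i-h_{i-1})a\,\omega=(h_i-h_{i-1})a\quad\text{for all }\omega\in C(X)\text{ with }\omega=1\text{ on }D_i.
\end{equation}
Choose $\sigma_i\in C(X,[0,1])$ equal to $1$ on $\supp h_{i-1}\cup\supp h_i$ and to $0$ on $D_i\setminus O_i$, and put
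\[R_i:=(1-\sigma_i)q+\sigma_iv_i^\ast.\]
The sets $\supp q$, $U_i$, and $U_{i+1}$ are pairwise disjoint, so
\begin{equation}\label{eq:kill}
R_ih_{i-1}a=R_ih_ia=R_iv_{i+1}=0.
\end{equation}

We claim that for $1\le i\le N+1$ there is $\omega_i\in C(X)$, equal to $1$ on $D_i$, such that
\[x_i:=q+h_{i-1}a+v_i\omega_i\in\GL(\mathcal A).\]
The case $i=N+1$ is what we want. For $i=1$ take $\omega_1:=q^2$. Then $x_1=(1+v_1q)q$ and $(v_1q)^2=0$.

Suppose that the claim holds for some $i\le N$. By \eqref{eq:kill},
\[\omega_{i+1}:=R_ix_i=(1-\sigma_i)q^2+\sigma_iv_i^\ast v_i\omega_i\]
belongs to $C(X)$. It equals $1$ on $D_i\cap O_i$ and on $D_i\setminus O_i$, hence on $D_i\supset D_{i+1}$. Put $y_i:=(h_i-h_{i-1})a+v_{i+1}$. By \eqref{eq:kill} we have $R_iy_i=0$, so $(y_iR_i)^2=0$. Using \eqref{eq:read}, we find that $\GL(\mathcal A)$ contains
\[(1+y_iR_i)x_i=x_i+y_i\omega_{i+1}=q+h_ia+v_i\omega_i+v_{i+1}\omega_{i+1}.\]
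Multiply this on the left by a real function equal to $0$ on $U_i$ and to $1$ on $\supp q\cup U_{i+1}$. This deletes the term $v_i\omega_i$ and gives $x_{i+1}\in\GL(\mathcal A)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem (1)]
The algebra $\mathcal A$ has a faithful trace. It is therefore enough to show that each two-sided zero divisor $a$ lies in $\GL(\mathcal A)$. Let $\epsilon>0$. Lemma \ref{Lem:zero} gives $a_1=ta$, $u\in\GL(\mathcal A)$, and a nonempty open set $O$ with $C_0(O)a_1=0$ and $\|ua_1-a\|<\epsilon$. We still have $a_1y=0$ for some $y\ne0$.

Apply the lemma to $a_1^\ast$ and $O$, and take adjoints. We obtain $a_2=a_1t'$, $u'\in\GL(\mathcal A)$, and a nonempty open set $O'\subset O$ with
\[C_0(O')a_2=a_2C_0(O')=0,\qquad\|ua_2u'-a\|<2\epsilon.\]
Choose $k\in C(X,[0,1])$ equal to $1$ outside $O'$ and vanishing on a nonempty open set. Then $a_2=ka_2k$ is a limit of elements $kbk$ with $b\in\Cc(G)$. These lie in $\GL(\mathcal A)$ by Proposition \ref{Prop:factor}. Hence so do $a_2$ and $ua_2u'$. Now let $\epsilon\to0$.
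\end{proof}

\section{Minimal actions of amenable groups}\label{Sec:amen}
Throughout this section $\Gamma$ is amenable. We prove the following theorem, which together with Proposition \ref{Prop:af} gives part (2) of the Main Theorem.

\begin{Thm}\label{Thm:amen}
The transformation groupoid of a minimal action of $\Gamma$ on an infinite compact space is narrow.
\end{Thm}

No freeness is assumed in this section, and minimality enters only in Section \ref{ss:end}.

\subsection{Piecewise translations}
Let $X$ be a compact $\Gamma$-space. Put $\widetilde X:=X\times\mathbb N$ and identify $X$ with $X\times\{1\}$. All subsets of $\widetilde X$ considered below meet only finitely many levels $X\times\{i\}$. A \emph{translation} is a map $(x,i)\mapsto(gx,j)$ from one level to another, where $g\in\Gamma$. A \emph{piecewise translation} is a map into $\widetilde X$ whose domain is a finite disjoint union of open subsets of $\widetilde X$, on each of which it is a translation. Such a map is a local homeomorphism.

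For $A\subset\widetilde X$ and an open set $B\subset\widetilde X$, write $A\precsim B$ if $A\subset\varphi(B)$ for some piecewise translation $\varphi$. For subsets of $X$ this is the relation of Section \ref{ss:sub}. We write $A+A'$ for the union of copies of $A$ and $A'$ placed on disjoint sets of levels, and $nA$ for the sum of $n$ copies of $A$. The relation $\precsim$ is transitive and additive, and it is preserved by taking preimages under equivariant continuous maps. If $A\precsim B$, then some open neighborhood of $A$ is also subequivalent to $B$. If $A$ is compact and $A\subset\varphi(B)$, then $A\subset\varphi(K)$ for a compact set $K\subset B\cap\dom\varphi$.

\subsection{Choosing one edge at each vertex}
Our first goal is Proposition \ref{Prop:grab}. We will prove it by a separation argument, and the next lemma excludes the measures which could obstruct that argument.

\begin{Lem}\label{Lem:conf}
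Let $A\subset\widetilde X$ be compact. Let $\alpha_\lambda\colon D_\lambda\to D'_\lambda$, $\lambda\in\Lambda$, be finitely many bijections between relatively clopen subsets of $A$, each the restriction of a translation. Assume that $\sum_\lambda(\chi_{D_\lambda}+\chi_{D'_\lambda})\ge3$ on $A$. Then there are functions $c_\lambda\in C(D_\lambda,\mathbb R)$ such that no probability measure $\nu$ on $A$ satisfies
\begin{equation}\label{eq:conf}
\nu(\alpha_\lambda(S))=\int_S\exp(c_\lambda)\,d\nu\qquad(\lambda\in\Lambda,\ S\subset D_\lambda\text{ Borel}).
\end{equation}
\end{Lem}
\begin{proof}
Let $\mathcal G$ be the graph with vertex set $A$ which has an edge labeled $\lambda$ from $x$ to $\alpha_\lambda(x)$ for each $x\in D_\lambda$. Walks may cross edges in either direction. They are labeled by words in $\Lambda\cup\Lambda^{-1}$, read from right to left. Call a walk \emph{reduced} if its label is a nonempty reduced word.

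Let $\mathbb F$ be the free group on $\Lambda$. Let $\tau(x)\subset\mathbb F$ be the set of reduced words, including the empty one, which label walks starting at $x$. For $w\in\tau(x)$, let $\alpha_w(x)$ be the endpoint of that walk. The map $\tau\colon A\to\{0,1\}^{\mathbb F}$ is continuous, and $\tau(\alpha_w(x))=\tau(x)w^{-1}$. Let $\mathcal G'$ be the graph on $\tau(A)$ with an edge $(\lambda,\omega)$ from $\omega$ to $\omega\lambda^{-1}$ whenever $\lambda\in\omega$. Then $\tau$ is a label-preserving covering map from $\mathcal G$ to $\mathcal G'$.

Choose a sequence $(\lambda_k,Q_k)_{k\ge4}$ in which every pair consisting of an element of $\Lambda$ and a clopen subset of $\{0,1\}^{\mathbb F}$ occurs infinitely often. Put
\[c_\lambda(x):=\sum_{k\ge4,\ \lambda_k=\lambda}\frac{\chi_{Q_k}(\tau(x))}{k!}.\]
These functions are continuous, and $1\le\exp(c_\lambda)\le6/5$. Suppose that $\nu$ satisfies \eqref{eq:conf}.

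\emph{Step 1: almost every component of $\mathcal G$ is a tree.}
Fix $w\in\mathbb F\setminus\{e\}$, of length $\ell$. For $x$ with $w\in\tau(x)$, let $c_w(x)$ be the sum of the functions $c_\lambda$ along the walk labeled $w$ from $x$, with signs according to the direction of crossing. This number depends only on $\tau(x)$, and \eqref{eq:conf} holds with $w$ in place of $\lambda$. Let $N_w$ be the Borel set of those $x$ for which the image of this walk in $\mathcal G'$ is closed and repeats no edge.

For $x\in N_w$ we have $c_w(x)=\sum_kn_k/k!$ with integers $|n_k|\le\ell$. Since a suitable pair $(\lambda,Q)$ singles out one edge of the image walk, $n_k=\pm1$ for infinitely many $k$. It follows that $c_w(x)\ne0$. Indeed, otherwise the integer $m!\sum_{k\le m}n_k/k!$ has absolute value at most $\ell/m$, so it vanishes for all large $m$, and then $n_m=0$ for all large $m$.

The sets $N_w\cap\{c_w>0\}$ and $N_w\cap\{c_w<0\}$ are preimages under $\tau$ of sets of points $\omega$ with $\omega w^{-1}=\omega$. Hence $\alpha_w$ maps each of them onto itself, and \eqref{eq:conf} forces both to be null. Thus $\nu(N_w)=0$.

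The maps $\alpha_w$ preserve null sets. So the Borel set $A_0$ of vertices whose component avoids $\bigcup_wN_w$ has full measure. There is no closed reduced walk in $A_0$. Indeed, its image in $\mathcal G'$ would contain a closed reduced subwalk with no repeated edge, and this subwalk would lift to a walk starting in some $N_w$.

\emph{Step 2: a mass transport.}
Write $\alpha_\lambda(y,i_\lambda)=(g_\lambda y,j_\lambda)$. Choose a nonempty finite set $T\subset\Gamma$ with $\sharp(T\cap g_\lambda^{-1}T)\ge\frac45\sharp T$ for all $\lambda$. For $y\in X$ define a finite graph $\mathcal G_y$ as follows. Its vertices are the pairs $(t,i)$ with $t\in T$ and $(ty,i)\in A_0$. It has an edge $[\lambda,t]$ from $(t,i_\lambda)$ to $(g_\lambda t,j_\lambda)$ whenever $t,g_\lambda t\in T$ and $(ty,i_\lambda)\in A_0\cap D_\lambda$.

A cycle in $\mathcal G_y$ would give a closed reduced walk in $A_0$, so $\mathcal G_y$ is a forest. The map $y\mapsto\mathcal G_y$ is Borel and takes finitely many values. For each of these finite forests, fix an injective map assigning to every edge one of its endpoints.

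For $x=(y,i_\lambda)\in A_0\cap D_\lambda$, let $p_\lambda(x)$ be the proportion of $t\in T$ such that $[\lambda,t]$ is an edge of $\mathcal G_{t^{-1}y}$ and is assigned its initial vertex. Define $q_\lambda(x)$ in the same way with the terminal vertex. Then $p_\lambda+q_\lambda\ge4/5$. For $x=(y,i)\in A_0$ we have
\[\sum_{\lambda:\,x\in D_\lambda}p_\lambda(x)+\sum_{\lambda:\,x\in D'_\lambda}q_\lambda(\alpha_\lambda^{-1}(x))\le1,\]
because the left side is the proportion of $t\in T$ for which the vertex $(t,i)$ of $\mathcal G_{t^{-1}y}$ is assigned to an edge. Integrating and using \eqref{eq:conf}, we get
\[1\ge\sum_\lambda\int_{D_\lambda}\bigl(p_\lambda+q_\lambda\exp(c_\lambda)\bigr)\,d\nu\ge\frac45\sum_\lambda\nu(D_\lambda).\]
Consequently
\[3\le\sum_\lambda\bigl(\nu(D_\lambda)+\nu(D'_\lambda)\bigr)\le\frac{11}{5}\sum_\lambda\nu(D_\lambda)\le\frac{11}{4},\]
a contradiction.
\end{proof}

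In the next proposition, a point $\xi$ of $K_1\cup K_2$ should be viewed as an edge with ends $\varphi_1(\xi)$ and $\varphi_2(\xi)$, one of which may be missing. When $X$ is totally disconnected and $O=\emptyset$, the statement amounts to \cite[Theorem B]{GL}.

\begin{Prop}\label{Prop:grab}
Let $\varphi_1,\varphi_2$ be piecewise translations, let $K_\sigma\subset\dom\varphi_\sigma$ $(\sigma=1,2)$ be compact, and let $O$ be an open set containing $\partial K_1\cup\partial K_2$. Let $A\subset\widetilde X$ be a compact set such that
\[\sharp\bigl(K_1\cap\varphi_1^{-1}(x)\bigr)+\sharp\bigl(K_2\cap\varphi_2^{-1}(x)\bigr)\ge3\qquad(x\in A).\]
Then there are disjoint open sets $B_1,B_2$ with
\[A\subset\varphi_1(B_1\cup O)\cup\varphi_2(B_2\cup O).\]
\end{Prop}
\begin{proof}
Put $A':=A\setminus(\varphi_1(O)\cup\varphi_2(O))$ and $H_\sigma:=K_\sigma\cap\varphi_\sigma^{-1}(A')$. These sets are compact, and we may assume $A'\ne\emptyset$. Since $H_\sigma$ misses $O$, it lies in $\inte(K_\sigma)$. Hence the restriction
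\[\pi_\sigma:=\varphi_\sigma|_{H_\sigma}\colon H_\sigma\to A'\]
is a local homeomorphism between compact spaces. Let $\Omega$ be a finite union of levels containing both domains. For $z\in C(\Omega,\mathbb R)$, the formula
\[(L_\sigma z)(x):=\sum_{\xi\in\pi_\sigma^{-1}(x)}z(\xi)\]
then defines a continuous function on $A'$.

Call $S\subset A'$ \emph{saturated} if $\pi_1^{-1}(S)=\pi_2^{-1}(S)$. Unions of saturated sets are saturated. So are closures, since each $\pi_\sigma$ is continuous and open and $H_\sigma$ is closed. Hence there is a largest saturated set $A_\infty$, and it is compact.

Put $H:=\pi_1^{-1}(A_\infty)=\pi_2^{-1}(A_\infty)$. Partition $H$ into finitely many relatively clopen sets $H^\lambda$ on each of which both $\pi_1$ and $\pi_2$ are translations. The maps
\[\alpha_\lambda:=\pi_2\circ(\pi_1|_{H^\lambda})^{-1}\colon\pi_1(H^\lambda)\to\pi_2(H^\lambda)\]
satisfy the hypotheses of Lemma \ref{Lem:conf} on $A_\infty$. Take the functions $c_\lambda$ given there. By the Tietze theorem, choose $c\in C(\Omega,\mathbb R)$ equal to $c_\lambda\circ\pi_1$ on each $H^\lambda$.

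We claim that $L_2z-L_1(\exp(c)z)$ is strictly positive on $A'$ for some $z\in C(\Omega,\mathbb R)$. Suppose not. By the Hahn--Banach theorem, some probability measure $\nu$ on $A'$ annihilates all these functions. Define measures $\nu_\sigma$ on $\Omega$ by $\int z\,d\nu_\sigma=\int L_\sigma z\,d\nu$. Then $\nu_2=\exp(c)\nu_1$, so the two measures have the same support.

Now $\nu_\sigma$ is concentrated on $H_\sigma$, and $\nu_\sigma(S)=\nu(\pi_\sigma(S))$ for each Borel set $S\subset H_\sigma$ on which $\pi_\sigma$ is injective. In particular $\supp\nu_\sigma=\pi_\sigma^{-1}(\supp\nu)$. Thus $\supp\nu$ is saturated and lies in $A_\infty$. The identity $\nu_2=\exp(c)\nu_1$ on $H^\lambda$ then says that $\nu$ satisfies \eqref{eq:conf}. This contradiction proves the claim.

For such a $z$, put $B_1:=\{z<0\}$ and $B_2:=\{z>0\}$. Each $x\in A'$ contributes at least one positive term to $L_2z-L_1(\exp(c)z)$, so it lies in $\varphi_1(B_1)\cup\varphi_2(B_2)$.
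\end{proof}

\subsection{Halving in subshifts of $[0,1]^\Gamma$}
The group acts on $[0,1]^\Gamma$ by $(gy)(h):=y(hg)$. In this space the error set $O$ of Proposition \ref{Prop:grab} can be controlled independently of the number of coordinates involved. The device is to cut different coordinates at different heights. It is an elementary form of the general position arguments of mean dimension theory (cf.~\cite{Lin}).

\begin{Prop}\label{Prop:halve}
Let $Y\subset[0,1]^\Gamma$ be closed and invariant, and put $W:=\{y\in Y:y(e)>0\}$. Let $A\subset\widetilde Y$ be compact.
\begin{enumerate}[\upshape (1)]
\item If $B\subset\widetilde Y$ is open and $3A\precsim2B$, then $A\precsim B+2W$.
\item If $3^hA\precsim2^hW$ for some $h\ge0$, then $A\precsim5W$.
\end{enumerate}
\end{Prop}
\begin{proof}
(1) Take a piecewise translation witnessing $3A\precsim2B$. Identify the three copies of $A$, and restrict the map to each of the two copies of $B$. This gives piecewise translations $\varphi_1,\varphi_2$ with domains in $B$ and compact sets $K_\sigma\subset\dom\varphi_\sigma$ satisfying the counting hypothesis of Proposition \ref{Prop:grab}. We will enlarge the sets $K_\sigma$ so as to control their boundaries.

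Let $B\subset Y\times\{1,\ldots,m\}$. By compactness there are a finite set $R\subset\Gamma$ and $\eta>0$ with the following property for $\sigma=1,2$. If $(y,j)\in K_\sigma$ and $y'\in Y$ satisfies $|y'(g)-y(g)|\le\eta$ for all $g\in R$, then $(y',j)\in\dom\varphi_\sigma$.

For $g\in R$ and $1\le j\le m$, choose \emph{pairwise disjoint} finite sets $\Theta_{g,j}\subset(0,1)$, each of which cuts $[0,1]$ into closed intervals of length less than $\eta$. Cutting the coordinate $y(g)$ at $\Theta_{g,j}$ for all $g\in R$ divides $Y\times\{j\}$ into finitely many closed boxes. Let $K'_\sigma$ be the union of the boxes meeting $K_\sigma$. Then $K'_\sigma$ is compact, $K_\sigma\subset K'_\sigma\subset\dom\varphi_\sigma$, and
\[\partial K'_1\cup\partial K'_2\subset\Delta:=\{(y,j):y(g)\in\Theta_{g,j}\text{ for some }g\in R\}.\]

Choose pairwise disjoint open sets $\Theta'_{g,j}$ with $\Theta_{g,j}\subset\Theta'_{g,j}\subset(0,1)$. The rule
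\[y\mapsto(g^{-1}y,j)\quad\text{when }y(e)\in\Theta'_{g,j}\]
defines a piecewise translation with domain in $W$. Its image $O$ is an open set containing $\Delta$, and $O\precsim W$.

Apply Proposition \ref{Prop:grab} to $K_1'$, $K_2'$, and $O$. Since $B_1$ and $B_2$ are disjoint, $\varphi_1(B_1)\cup\varphi_2(B_2)\precsim B$. Also $\varphi_1(O)\cup\varphi_2(O)\precsim2W$. This proves (1).

(2) Apply (1) to the compact set $3^{j-1}A$ and to $B=(2^{j-1}+2)W$. It shows that $3^jA\precsim(2^j+4)W$ implies $3^{j-1}A\precsim(2^{j-1}+4)W$. Descend from $j=h$ to $j=1$.
\end{proof}

\subsection{Sets with small boundary}
The following is the lemma of Petridis \cite{Pet}, with the order of multiplication reversed. We include its short proof.

\begin{Lem}\label{Lem:pet}
Let $F\subset\Gamma$ be finite with $e\in F$, and let $\delta>0$. There is a nonempty finite set $T\subset\Gamma$ such that
\[\sharp(FTS\setminus TS)\le\delta\,\sharp(TS)\quad\text{for every finite }S\subset\Gamma.\]
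\end{Lem}
\begin{proof}
Take a nonempty finite set $T_0$ with $\sharp(FT_0)\le(1+\delta)\sharp T_0$. Among its nonempty subsets, let $T$ minimize $\kappa:=\sharp(FT)/\sharp T$. Then $\kappa\le1+\delta$, and $\sharp(FT')\ge\kappa\,\sharp T'$ for all $T'\subset T$.

We show that $\sharp(FTS)\le\kappa\,\sharp(TS)$ by adding elements to $S$ one at a time. When $g$ is added, put $T':=\{t\in T:tg\in TS\}$. The set $TS$ gains exactly $\sharp T-\sharp T'$ elements. Since $FT'g\subset FTS$, the set $FTS$ gains at most $\sharp(FT)-\sharp(FT')\le\kappa(\sharp T-\sharp T')$ elements.
\end{proof}

We need to turn this estimate into a subequivalence. For that we work on the full shift $\Sigma:=\{0,1\}^\Gamma$. The resulting subequivalence \eqref{eq:shift} is, for countable $\Gamma$, also a consequence of the comparison theorem of \cite{GL}. We derive it from Proposition \ref{Prop:grab} by splicing edges, a method used for degree splitting in distributed computing \cite{GHK}.

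By a \emph{graph over $\Sigma$} we mean a clopen set $H\subset\widetilde\Sigma$ of edges together with two piecewise translations $\varphi_1,\varphi_2$ with domain $H$. A pair $(\xi,\sigma)$ with $\varphi_\sigma(\xi)=x$ is a \emph{half-edge} at $x$, and the degree $d(x)$ is the number of half-edges at $x$. As $\Sigma$ is totally disconnected, $d$ is locally constant and the half-edges at $x$ can be enumerated continuously in $x$. An \emph{orientation} is a clopen partition $H=H_1\sqcup H_2$. We say that $\xi\in H_\sigma$ points to $\varphi_\sigma(\xi)$.

\begin{Lem}\label{Lem:split}
Every graph over $\Sigma$ has an orientation in which at least $(d(x)-5)/2$ edges point to each $x\in\widetilde\Sigma$.
\end{Lem}
\begin{proof}
We use induction on the maximal degree $D$. The case $D\le5$ is trivial. Let $D\ge6$, and let $A$ be the clopen set of vertices of degree $D$. At each $x\in A$ choose two disjoint triples of half-edges, continuously in $x$. Attach the first triple to the first copy of $x$ in $2A$ and the second triple to the second copy, and discard all other half-edges.

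Proposition \ref{Prop:grab} applies to $2A$ with clopen sets $K_\sigma$ and with $O=\emptyset$. By compactness we may take $B_1,B_2$ clopen. We can therefore select two half-edges at each $x\in A$, continuously in $x$, in such a way that all selected half-edges belong to distinct edges.

For each $x\in A$, remove the two selected edges and insert one new edge joining their other ends. The new edges are indexed by a copy of $A$, and the result is again a graph over $\Sigma$. The degree has dropped by $2$ on $A$ and is unchanged elsewhere. Orient the new graph by the induction hypothesis.

The new edge indexed by $x$ points to one of its two ends. Direct the removed edge containing that end toward it, and direct the other removed edge toward $x$. The number of incoming edges increases by $1$ on $A$ and is unchanged elsewhere, as required.
\end{proof}

For finite sets $F,T\subset\Gamma$ and a subset $S$ of a $\Gamma$-set $Y$, put
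\[J(S):=TS\cap F(Y\setminus TS).\]
This operation commutes with taking preimages under equivariant maps.

\begin{Prop}\label{Prop:small}
Let $F\subset\Gamma$ be finite and symmetric with $e\in F$, and let $n\in\mathbb N$. There are nonempty finite sets $T\subset R\subset\Gamma$ such that, for every compact $\Gamma$-space $Y$ and every open set $S\subset Y$,
\[n\bigl(J(S)\setminus R\,\partial S\bigr)\precsim Y.\]
\end{Prop}
\begin{proof}
Put $\epsilon:=1/(4n+20)$, and take $T$ from Lemma \ref{Lem:pet} with $\delta=\epsilon/\sharp F$. For a finite set $S\subset\Gamma$ we have $J(S)\subset F(FTS\setminus TS)$, and hence $\sharp J(S)\le\epsilon\,\sharp(TS)$.

Choose a nonempty finite set $L\subset\Gamma$ with $\sharp(TT^{-1}FL)\le2\,\sharp L$. For an arbitrary $S\subset\Gamma$, the set $J(S)\cap L$ does not change when $S$ is replaced by $S\cap T^{-1}FL$. Therefore
\begin{equation}\label{eq:dens}
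\sharp(J(S)\cap L)\le2\epsilon\,\sharp L\qquad(S\subset\Gamma).
\end{equation}

Put $\Sigma_0:=\{\omega\in\Sigma:\omega(e)=1\}$, and consider the clopen set $J_0:=J(\Sigma_0)$. We claim that
\begin{equation}\label{eq:shift}
nJ_0\precsim\Sigma.
\end{equation}
Let $M$ be the maximum of $\sharp\{g\in L:g\omega\in J_0\}$ over $\omega\in\Sigma$. Applying \eqref{eq:dens} to $S=\{g:\omega(g)=1\}$ gives $M\le2\epsilon\,\sharp L$. If $M=0$, then $J_0$ is empty. Otherwise choose $k\ge0$ with $M\le2^k<2M$.

We show that for $0\le j\le k$ there is a piecewise translation with clopen domain in $2^{k-j}\Sigma$ under which each point of $J_0$ has at least $2^{-j}\sharp L-5$ preimages. For $j=0$, order $L$, and send $(\omega,l)$ to $g\omega$ when $g$ is the $l$-th element of $L$ with $g\omega\in J_0$. Each point of $J_0$ then has $\sharp L$ preimages.

Given such a map for some $j<k$, extend it by the identity to all of $2^{k-j}\Sigma$. Its restrictions to the two halves of the domain define a graph with edge set $2^{k-j-1}\Sigma$. Orient this graph by Lemma \ref{Lem:split}, and send each edge to the vertex to which it points. Each point of $J_0$ now has at least $(2^{-j}\sharp L-10)/2$ preimages, which is the assertion for $j+1$.

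For $j=k$ the number of preimages is at least $1/(4\epsilon)-5=n$. Enumerating them continuously proves \eqref{eq:shift}.

Thus there are finitely many pairwise disjoint clopen sets $Q_\beta\subset\Sigma$, elements $g_\beta\in\Gamma$, and indices $l_\beta$ such that $J_0\subset\bigcup_{l_\beta=l}g_\beta Q_\beta$ for each $1\le l\le n$. Choose a finite set $R_0\subset\Gamma$ such that every $Q_\beta$ depends only on the coordinates in $R_0$. Put $R:=T\cup\bigcup_\beta g_\beta R_0^{-1}$.

Given $Y$ and $S$, define $\rho\colon Y\to\Sigma$ by $\rho(y)(g):=\chi_S(gy)$. This map is equivariant, and $\rho^{-1}(J_0)=J(S)$. Its coordinates in $R_0$ are locally constant outside $R_0^{-1}\partial S$. So the open sets $Q'_\beta:=\inte(\rho^{-1}(Q_\beta))$ are pairwise disjoint and contain $\rho^{-1}(Q_\beta)\setminus R_0^{-1}\partial S$. It follows that
\[J(S)\setminus R\,\partial S\subset\bigcup_{l_\beta=l}g_\beta Q'_\beta\qquad(1\le l\le n),\]
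which is the desired subequivalence.
\end{proof}

\subsection{Construction of the filtration}\label{ss:end}
\begin{proof}[Proof of Theorem \ref{Thm:amen}]
Let $X$ be an infinite minimal compact $\Gamma$-space. It suffices to find a $(C,U)$-filtration for $C=F\times X$, where $F\subset\Gamma$ is finite and symmetric, $e\in F$, and $U$ is nonempty and open. In this case $C\cdot D=FD$ for $D\subset X$. We make the following choices, in order.
\begin{enumerate}[(i)]
\item By Lemma \ref{Lem:basic}, choose a nonempty open set $W_0$ with $6W_0\precsim U$. Choose a nonzero $f_0\in C(X,[0,1/2])$ supported in $W_0$.
\item By minimality, choose $h$ such that $2^h$ translates of $\{f_0>0\}$ cover $X$.
\item Take $T\subset R$ from Proposition \ref{Prop:small} for $F$ and $n=3^h$.
\item By Lemma \ref{Lem:basic}, choose a nonempty open set $W_1\subset W_0$ with $(2\sharp R)W_1\precsim W_0$. Choose $f_1\in C(X,[0,1])$ supported in $W_1$ and attaining the value $1$.
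\end{enumerate}
Put $f:=\max(f_0,f_1)$, and define an equivariant map $\pi\colon X\to[0,1]^\Gamma$ by $\pi(x)(g):=f(gx)$. Its image $Y$ is a minimal compact $\Gamma$-space. Put
\[W:=\{y\in Y:y(e)>0\},\qquad W':=\{y\in Y:y(e)>1/2\}.\]
Then $\pi^{-1}(W)\subset W_0$ and $\pi^{-1}(W')\subset W_1$. By (ii), $Y\precsim2^hW$ in $Y$.

Choose $g_1,\ldots,g_N\in\Gamma$ such that the sets $g_j\{y\in Y:y(e)>3/4\}$ cover $Y$, and choose distinct numbers $\theta_1,\ldots,\theta_N\in(1/2,3/4)$. Define open subsets of $Y$ by
\[S_i:=\bigcup_{j\le i}g_j\{y:y(e)>\theta_j\},\qquad Z_i:=TS_i\qquad(0\le i\le N).\]
The sets $Z_i$ increase from $\emptyset$ to $Y$. Fix $i\ge1$, and put
\[\Delta:=g_i\{y:y(e)\ge\theta_i\}\cup\bigcup_{j<i}g_j\{y:y(e)=\theta_j\}.\]
Then $\cl(S_i)\subset S_{i-1}\cup\Delta$ and $\partial S_{i-1}\subset\Delta$. Hence the interface $I:=\cl(Z_i)\cap F(Y\setminus Z_{i-1})$ satisfies
\[I\subset J(S_{i-1})\cup T\Delta\subset\bigl(J(S_{i-1})\setminus R\,\partial S_{i-1}\bigr)\cup R\Delta.\]

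The first set in the definition of $\Delta$ is contained in $g_iW'$. The union over $j<i$ is subequivalent to $W'$, because the numbers $\theta_j$ have pairwise disjoint neighborhoods in $(1/2,1)$. Thus $\Delta\precsim2W'$, and $R\Delta$ has an open neighborhood $O$ with $O\precsim(2\sharp R)W'$.

The compact set $A:=I\setminus O$ lies in $J(S_{i-1})\setminus R\,\partial S_{i-1}$. By (iii),
\[3^hA\precsim Y\precsim2^hW.\]
Proposition \ref{Prop:halve} (2) gives $A\precsim5W$. Therefore $I\precsim5W+(2\sharp R)W'$ in $Y$.

Finally, the $i$-th interface of the chain $(\pi^{-1}(Z_j))_j$ in $X$ is contained in $\pi^{-1}(I)$, and
\[\pi^{-1}(I)\precsim5W_0+(2\sharp R)W_1\precsim6W_0\precsim U.\]
So this chain is a $(C,U)$-filtration.
\end{proof}

\section{Applications of the Main Theorem to crossed products}\label{Sec:app}
\begin{proof}[Proof of Corollary \ref{Cor:A}]
If $X$ is finite, then $\Gamma$ acts freely and transitively, and the crossed product is a matrix algebra. If $X$ is infinite, the transformation groupoid is minimal, essentially principal, and narrow. It has an invariant probability measure because $\Gamma$ is amenable. So the Main Theorem applies.

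The two formulations are equivalent by the theorem of Archbold and Spielberg \cite{AS}: for amenable $\Gamma$, the algebra $C(X)\rtimes\Gamma$ is simple if and only if the action is minimal and topologically free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:B}]
The product action is minimal and topologically free, and it preserves a product probability measure. Its transformation groupoid is narrow by Theorem \ref{Thm:amen} and Proposition \ref{Prop:prod}. Apply part (1) of the Main Theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:C}]
The first two statements hold for every unital \Cs-algebra of stable rank one \cite{Rie,Rie87}. Thiel \cite{Thi} proved that, in a separable unital simple non-elementary \Cs-algebra of stable rank one, every strictly positive lower semicontinuous affine function on the normalized quasitraces is the rank of a positive element of the stabilization. Since $\mathcal A$ is nuclear, its quasitraces are traces \cite{Haa}. This gives the last statement.
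\end{proof}

\begin{Rem}\label{Rem:sharp}
Each hypothesis of Corollary \ref{Cor:A} is needed. The trivial group acting on $\mathbb T^2$ is free but not minimal. The group $\mathbb Z^2$ acting on a point is minimal but not topologically free. In both cases the crossed product is $C(\mathbb T^2)$, which has stable rank two \cite{Rie}. The action of the free group of rank two on its boundary is minimal and topologically free, but its reduced crossed product contains a non-unitary isometry and so does not have stable rank one.
\end{Rem}

\begin{Rem}
Our argument does not establish the uniform Rokhlin property or dynamical comparison for general minimal actions. It compares only the particular sets which occur as interfaces, and these come from a factor generated by one function of small support.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{AL} M.~Alboiu, J.~Lutley, \emph{The stable rank of diagonal ASH algebras and crossed products by minimal homeomorphisms}, M\"unster J. Math. 15 (2022).
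\bibitem{AS} R.~J.~Archbold, J.~S.~Spielberg, \emph{Topologically free actions and ideals in discrete C$^\ast$-dynamical systems}, Proc. Edinburgh Math. Soc. 37 (1994), 119--124.
\bibitem{AP} D.~Archey, N.~C.~Phillips, \emph{Permanence of stable rank one for centrally large subalgebras and crossed products by minimal homeomorphisms}, J. Operator Theory 83 (2020); arXiv:1505.00725.
\bibitem{BGK} J.~Bell, S.~Geffen, D.~Kerr, \emph{Stable rank one in nonnuclear crossed products}, arXiv:2511.20132.
\bibitem{ET} G.~Elek, \'A.~Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.
\bibitem{GHK} M.~Ghaffari, J.~Hirvonen, F.~Kuhn, Y.~Maus, J.~Suomela, J.~Uitto, \emph{Improved distributed degree splitting and edge coloring}, Distrib. Comput. 33 (2020).
\bibitem{GK} J.~Giol, D.~Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. 639 (2010), 107--119.
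\bibitem{GL} E.~Glasner, C.~Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.
\bibitem{Haa} U.~Haagerup, \emph{Quasitraces on exact C$^\ast$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014), 67--92.
\bibitem{LN} C.~G.~Li, Z.~Niu, \emph{Stable rank of $\mathrm C(X)\rtimes\Gamma$}, arXiv:2008.03361.
\bibitem{Lin} E.~Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. Inst. Hautes \'Etudes Sci. 89 (1999), 227--262.
\bibitem{Nar22} P.~Naryshkin, \emph{Polynomial growth, comparison, and the small boundary property}, Adv. Math. 406 (2022).
\bibitem{Nar24} P.~Naryshkin, \emph{URP, comparison, mean dimension, and sharp shift embeddability}, preprint, 2024.
\bibitem{Pet} G.~Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica 32 (2012), 721--733.
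\bibitem{Rie} M.~A.~Rieffel, \emph{Dimension and stable rank in the K-theory of C$^\ast$-algebras}, Proc. London Math. Soc. 46 (1983), 301--333.
\bibitem{Rie87} M.~A.~Rieffel, \emph{The homotopy groups of the unitary groups of non-commutative tori}, J. Operator Theory 17 (1987), 237--254.
\bibitem{Ror} M.~R{\o}rdam, \emph{On the structure of simple C$^\ast$-algebras tensored with a UHF-algebra}, J. Funct. Anal. 100 (1991), 1--17.
\bibitem{Suz} Y.~Suzuki, \emph{Almost finiteness for general {\'e}tale groupoids and its applications to stable rank of crossed products}, Int. Math. Res. Not. IMRN (2020); arXiv:1702.04875.
\bibitem{Thi} H.~Thiel, \emph{Ranks of operators in simple C$^\ast$-algebras with stable rank one}, Comm. Math. Phys. 377 (2020), 37--76.
\bibitem{Vil} J.~Villadsen, \emph{On the stable rank of simple C$^\ast$-algebras}, J. Amer. Math. Soc. 12 (1999), 1091--1102.
\end{thebibliography}
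\end{document}
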